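\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,microtype}
\usepackage[letterpaper,textwidth=5.9in,textheight=8.4in,centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\Dop}{\mathsf D}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\gen}{\operatorname{genus}}
\newcommand{\gwp}{g_{\mathrm{WP}}}
\newcommand{\eps}{\varepsilon}

\title[Weil--Petersson diameter in all ranges]{The Weil--Petersson diameter of moduli space for every genus and number of punctures}
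\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32G15, 30F60, 53C22}
\keywords{Weil--Petersson metric, moduli space, diameter, ribbon graph}

\begin{document}
\begin{abstract}
We prove that the Weil--Petersson diameter of $\M_{g,n}$ is comparable to $\sqrt g\log(g+1)+\sqrt n$, with constants independent of both $g$ and $n$. When $n=o(g\log^2g)$, its ratio to $\sqrt g\log g$ lies asymptotically between $2/5$ and $\frac53\sqrt\pi<3$. The lower bound comes from a volume estimate valid for every metric ball. The upper bound comes from removing common subsurfaces from two given surfaces.
\end{abstract}
\maketitle

\section{Introduction}

Consider the Teichm\"uller space $\T_{g,n}$ of hyperbolic surfaces of genus $g$ with $n$ cusps, with the Weil--Petersson metric normalized by \eqref{eq:norm}. Dividing by the full mapping class group gives the moduli space $\M_{g,n}$, in which the punctures are unlabelled. Dividing by the pure mapping class group gives the labelled space $\M^*_{g,n}$. Both have compact completions, and we denote their diameters by $D_{g,n}$ and $D^*_{g,n}$. The index $n$ is dropped when it is zero.

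Our first theorem gives the order of the diameter for all topological types at once.

\begin{theorem}\label{thm:order}
Whenever $3g-3+n\geq1$,
\[
 D_{g,n}\asymp\sqrt g\log(g+1)+\sqrt n,
 \qquad
 D^*_{g,n}\asymp\sqrt{g+n}\,\log(g+n),
\]
and the implied constants are universal.
\end{theorem}

The second locates the coefficient of $\sqrt g\log g$ within a factor less than $7.4$.

\begin{theorem}\label{thm:const}
There is a universal $C$ such that, as $g\to\infty$, uniformly in $n\geq0$,
\[
 \tfrac25\sqrt g\log g-C\sqrt g\ \leq\ D_{g,n}\ \leq\
 \bigl(\tfrac53\sqrt\pi+o(1)\bigr)\sqrt g\log g+C\sqrt n .
\]
Moreover, some point of $\M_g$ is within $(\sqrt\pi+o(1))\sqrt g\log g$ of every other point.
\end{theorem}

\begin{remark}
Thus $D_{g,n}\asymp\sqrt g\log g$ precisely in the range $n=O(g\log^2g)$. We do not prove that $D_g/(\sqrt g\log g)$ converges. Theorem~\ref{thm:const} only places its limit points in $[0.4,\,2.96]$.
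\end{remark}

Cavendish--Parlier \cite{CP} showed that $D_{g,n}$ has order $\sqrt n$ for fixed $g$. For fixed $n$ they proved $D_{g,n}=O(\sqrt g\log g)$, with an unspecified constant, and proposed volume comparison as a route to a matching lower bound. Wu \cite{Wu} recently carried this out: in the normalization used here, he proved for each fixed $n$ that
\[
 \liminf_{g\to\infty}\frac{D_{g,n}}{\sqrt g\log g}\geq\frac1{454\sqrt6}.
\]
Theorem~\ref{thm:const} multiplies this constant by more than $440$ and lets $n$ vary freely. Related results include the work of Rafi--Tao \cite{RT} on the Teichm\"uller diameter of the thick part, and that of Abadie \cite{Ab} on combinatorial models for the Weil--Petersson metric.

\subsection*{Strategy for the lower bounds}
Call a surface \emph{thick} if its systole is at least $3/2$. We follow the plan of \cite{Wu}, whose central step is an integrated Ricci bound.

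\begin{theorem}\label{thm:ricci}
If a unit-speed geodesic $\gamma:[0,L]\to\T_g$ has thick endpoints and projects to a minimizing path in $\M_g$, then
\[
 \int_0^L-\Ric(\dot\gamma,\dot\gamma)\,dt\leq\tfrac{25}6\,L .
\]
\end{theorem}

The corresponding constant in \cite{Wu}, for endpoints of systole at least $1$, is $823\,580$. The reduction to the Bergman density and the comparison with twisted paths are Wu's. There are two main changes. First, the distortion of a twist about a curve of length $\ell\leq3/2$ turns out to be at most $e^{-11/\ell}$, because it involves only products of opposite Fourier modes. So the comparison applies to curves that are not very short. Second, we sum over collars with a Green function instead of a packing argument.

A flow which opens short curves then removes all thickness assumptions from the resulting volume bound.

\begin{theorem}\label{thm:ball}
For every $X\in\M_g$ and $R>0$,
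\[
 \Vol B(X,R)\leq\exp\bigl(Cg+5\sqrt g\,R\bigr),
\]
with $C$ universal.
\end{theorem}

Since $\log\Vol\M_g=2g\log g+O(g)$ \cite{Mir}, this gives the constant $2/5$. It also shows that, seen from any base point, all but a proportion $e^{Cg-5\eps g\log g}$ of $\M_g$ lies beyond distance $(\frac25-\eps)\sqrt g\log g$.

\subsection*{Strategy for the upper bounds}
The punctures can be separated from the genus at cost $O(\sqrt{g+n})$, which gives the upper bounds in Theorem~\ref{thm:order}. For Theorem~\ref{thm:const} we exhaust a surface by $k$ nested subsurfaces, each with boundary length $O(g)$, and select pieces between consecutive boundaries. All the pieces can be pinched off together at cost $\sqrt{4\pi g}\log k+O(\sqrt g)$. Using Davenport--Schinzel sequences, we show that about $g^{1/2}$ layers cut almost all of the genus into bounded pieces. Given two surfaces, we also allow large pieces that occur in both. One of the two surfaces then needs only about $g^{1/3}$ layers, and $\sqrt{4\pi}(\frac12+\frac13)=\frac53\sqrt\pi$.

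The exponent $1/2$ matches Parlier's recent cut systems of total length $O(g^{3/2}\sqrt{\log g})$ \cite{Pa}. We need separating curves with control of extremal length, and do not use that result. The exponent $1/3$ is the one known for decomposing two random permutations into common patterns \cite{EGR,GJ}.

\subsection*{Plan of the paper}
Section~\ref{sec:back} collects background. Sections~\ref{sec:collar}--\ref{sec:ball} prove Theorems~\ref{thm:ricci} and \ref{thm:ball} and the lower bound in Theorem~\ref{thm:const}. Section~\ref{sec:punct} proves Theorem~\ref{thm:order}. The pieces are selected in Section~\ref{sec:pieces} and pinched off in Section~\ref{sec:final}.

\section{Notation and geometric background}\label{sec:back}

The letters $C,c$ stand for positive universal constants, and subscripts indicate any dependence. We put $N=2g-2+n$ and write $d$ for Weil--Petersson distance.

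\subsection{The metric and its completion}
A tangent vector at $X$ is represented by a harmonic Beltrami differential $\mu$, and
\begin{equation}\label{eq:norm}
 \|\mu\|^2=\int_X|\mu|^2\,dA .
\end{equation}
Any other representative has larger $L^2$ norm. This gives Linch's comparison with the Teichm\"uller distance \cite{Li},
\begin{equation}\label{eq:linch}
 d\leq\sqrt{2\pi N}\,d_T .
\end{equation}
It also shows that filling in punctures is $1$-Lipschitz, since by the Schwarz lemma it decreases the hyperbolic area form. In particular,
\begin{equation}\label{eq:forget}
 D_g\leq D_{g,n}\quad(g\geq2),\qquad D^*_{g,n}\leq D^*_{g,n+1}.
\end{equation}

We use the following standard facts; see \cite{Ma,W08} and \cite[Section 2]{CP}. The metric is K\"ahler with negative curvature, and $J$ denotes its complex structure. Any two points of moduli space are joined by a minimizing path which lifts to a geodesic of $\T_{g,n}$. The completion consists of noded surfaces, and each stratum carries the product metric of its components. A multicurve of total length $\ell$ can be pinched along a path of length at most $\sqrt{2\pi\ell}$. From \cite[Theorems 1.1 and 1.2]{CP} we take
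\begin{equation}\label{eq:CP}
 D_{0,n}\leq C\sqrt n,\qquad D_{g,1}\leq C\sqrt g\log(g+1).
\end{equation}

\subsection{Collars and variations of length}
The cyclic cover of a simple closed geodesic $\alpha$ of length $\ell$ is the cylinder
\[
 \{\zeta=x+iy:|y|<\pi/2\}/\ell\mathbb Z,\qquad\text{with metric }|d\zeta|/\cos y .
\]
The standard collar $\mathcal C_\alpha$ is $\{|y|<\tau\}$, where $\cos\tau=\tanh(\ell/2)$. Thus
\begin{equation}\label{eq:tau}
 \tanh(\ell/2)\leq\pi/2-\tau\leq\ell/2 .
\end{equation}
Curves of length at most $7/4$ are pairwise disjoint, and so are their collars. On a closed surface, a point $z$ with $\sinh\inj(z)<1$ lies in a standard collar, and there $\sinh\inj(z)=\sinh(\ell/2)/\cos y$ \cite[Chapter 4]{Bu}.

On the cylinder write $\mu=\overline f\cos^2y$, with $f=\sum_kc_ke^{i\xi_k\zeta}$ and $\xi_k=2\pi k/\ell$. Then
\begin{equation}\label{eq:mass}
 \int_{\mathcal C_\alpha}|\mu|^2dA=\ell\sum_km_k|c_k|^2,\qquad
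 m_k=\int_{-\tau}^\tau e^{-2\xi_ky}\cos^2y\,dy .
\end{equation}
Here $m_k=m_{-k}$ increases with $|k|$, and
\begin{equation}\label{eq:mk}
 m_0=\tau+\sin\tau\cos\tau\geq\frac\pi2-\frac{\ell^3}{12},\qquad
 m_k\geq\frac{\cos^2\tau\,\sinh(2\xi_k\tau)}{\xi_k}\quad(k\geq1).
\end{equation}

As in \cite{Wu}, set $r_\alpha=\sqrt{\ell_\alpha}$, $\lambda_\alpha=\nabla r_\alpha$, $a_\alpha(v)=\langle\lambda_\alpha,v\rangle$ and $b_\alpha(v)=\langle J\lambda_\alpha,v\rangle$. For the vector $v$ represented by $\mu$, define
\begin{gather*}
 Q_\alpha=\iint|f-c_0|^2\cos^4y\,dx\,dy,\qquad
 Z_\alpha=\frac{\pi\ell}2\sum_{k\ne0}\frac{c_kc_{-k}}{1+\xi_k^2},\\
 U_\alpha=\sum_{k\neq0}\frac{\ell|c_k|^2}{1+\xi_k^2}\int_{-\pi/2}^{\pi/2}e^{-2\xi_ky}\cos^2y\,dy .
\end{gather*}
Wolpert's variation formulas \cite[Theorem 3.3]{W08} hold for every length. In the form of \cite[Lemma 3.5]{Wu}, after integration in $x$, they read
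\begin{gather}
 a_\alpha^2+b_\alpha^2=\tfrac14\ell|c_0|^2,\label{eq:first}\\
 \Hess r_\alpha(v,v)=\frac{3b_\alpha^2}{r_\alpha}+H_\alpha(v,v),\qquad
 H_\alpha(v,v)=\frac{2U_\alpha-\operatorname{Re}Z_\alpha}{2\pi r_\alpha}.\label{eq:second}
\end{gather}
Since $|Z_\alpha|\leq U_\alpha$, the function $r_\alpha$ is convex. The integrals of $e^{-2\xi y}\cos^4y$ and $e^{-2\xi y}\cos^2y$ over $|y|<\pi/2$ have ratio $3/(\xi^2+4)$. Hence $U_\alpha\leq\frac{\xi_1^2+4}{3(\xi_1^2+1)}Q_\alpha$, and
\begin{equation}\label{eq:HQ}
 0\leq r_\alpha H_\alpha(v,v)\leq\tfrac15Q_\alpha\qquad(\ell_\alpha\leq3/4).
\end{equation}
If $\ell\leq7/4$, then $\tau>\pi/4$ and $m_0>5/4$. For any family of such curves, \eqref{eq:mass} and \eqref{eq:first} give the first inequality below, and the second is its dual:
\begin{equation}\label{eq:bessel}
 \sum_\alpha(a_\alpha^2+b_\alpha^2)\leq\tfrac15\|v\|^2,\qquad
 \Bigl\|\sum_\alpha e_\alpha\lambda_\alpha\Bigr\|^2\leq\tfrac15\sum_\alpha e_\alpha^2\quad(e_\alpha\in\mathbb R).
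\end{equation}

\subsection{Opening short curves}

\begin{lemma}\label{lem:flow}
There is an injective map $\Psi$ of $\M_{g,n}$, or of $\M^*_{g,n}$, into its thick part such that $d(X,\Psi X)\leq C\sqrt N$ for all $X$, and $\Vol E\leq e^{CN}\Vol\Psi(E)$ for all Borel sets $E$.
\end{lemma}

\begin{proof}
Choose a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,3/2]$ and to $0$ on $[7/4,\infty)$, and let $W=\sum_\alpha\chi(\ell_\alpha)\lambda_\alpha$. At most $3g-3+n$ terms are nonzero at any point, so $\|W\|\leq C\sqrt N$ by \eqref{eq:bessel}.

Riera's formula \cite{Ri} gives $\|\lambda_\alpha\|^2\geq1/2\pi$, and $\langle\lambda_\alpha,\lambda_\beta\rangle\geq0$ for disjoint curves. Hence $Wr_\alpha\geq1/2\pi$ whenever $\ell_\alpha\leq3/2$. By Mumford compactness the flow of $W$ exists for all positive times. Its time-$8$ map $\Psi$ has thick image, since $8>2\pi\sqrt{3/2}$. Finally $\Delta r_\alpha\geq0$ by convexity, so
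\[
 \operatorname{div}W\geq\sum_\alpha2r_\alpha\chi'(\ell_\alpha)\|\lambda_\alpha\|^2\geq-CN.\qedhere
\]
\end{proof}

\section{Explicit estimates over short collars}\label{sec:collar}

In Sections~\ref{sec:collar}--\ref{sec:ball} the surfaces are closed. Let $\Dop=2(2-\Delta)^{-1}$, a positivity preserving self-adjoint operator with $\Dop1=1$. Let $\B(z)=\sup_{\|\mu\|=1}|\mu(z)|^2$ be the Bergman density. The curvature formula for the metric gives
\begin{equation}\label{eq:ricB}
 -\Ric(v,v)\leq4\int_X|\mu|^2\,\Dop\B\,dA;
\end{equation}
see \cite{BW} and the proof of \cite[Proposition 4.3]{Wu}. For $p=2,4$, let $K_{\alpha,p}$ be the function on $X$ obtained by summing $\cos^py$ over all preimages in the cyclic cover. Put
\[
 \omega(\ell)=\Bigl(\frac1\ell-\frac43\Bigr)_+ .
\]

\subsection{The Bergman density}

\begin{lemma}\label{lem:berg}
Everywhere on $X$, we have $\B\leq0.925+\frac23\sum_\alpha\omega(\ell_\alpha)K_{\alpha,4}$.
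\end{lemma}

\begin{proof}
Teo's estimate \cite[Proposition 3.1]{Teo} is
\[
 \B(z)\leq\frac3{4\pi\,\bigl(1-\sech^6(\inj(z)/2)\bigr)} .
\]
This is less than $0.925$ if $\sinh\inj(z)\geq0.68$. Otherwise $z$ lies in a collar and $\sinh(\ell/2)<0.68s$, where $s=\cos y$. Then $\ell<1.28$, $\tau>0.93$, and $\varrho:=2s/\ell>1.47$. Cauchy--Schwarz in \eqref{eq:mass}, together with \eqref{eq:mk}, gives
\begin{equation}\label{eq:kernel}
 \B(z)\leq\frac{s^4}{\ell m_0}
 +\pi\varrho^4\Bigl(\frac\ell2\coth\frac\ell2\Bigr)^2
 \sum_{k\geq1}\frac{k(q_+^k+q_-^k)}{1-e^{-4\xi_k\tau}},
\end{equation}
where $q_\pm=e^{-4\pi(\tau\mp|y|)/\ell}$. The denominators in the sum exceed $1-e^{-18}$, and $(\frac\ell2\coth\frac\ell2)^2\leq e^{\ell^2/6}$. Since $\varrho\leq2/\ell$ and $q_-\leq e^{-11.6/\ell}$, the terms containing $q_-$ contribute less than $0.003$.

For the terms containing $q_+$, \eqref{eq:tau} gives $\tau-|y|\geq s+s^3/6-\ell/2$. Therefore $q_+\leq e^{-2\pi(\varrho-1)}e^{-1.53s^2}$, while $\ell^2/6=2s^2/3\varrho^2\leq0.31s^2$. Apart from the denominators, these terms contribute at most $G(\varrho)e^{-1.2s^2}$, where
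\[
 G(\varrho)=\frac{\pi\varrho^4}{4\sinh^2(\pi(\varrho-1))} .
\]
The function $G$ decreases on $(1,\infty)$, with $G(1.47)<0.86$, $G(1.8)<0.22$ and $G(2.3)<0.03$.

Now consider the first term of \eqref{eq:kernel}. By \eqref{eq:mk}, $m_0\geq3/2$ for $\ell\leq3/4$, and $\ell m_0\geq9/8$ for $3/4\leq\ell\leq1.28$. So $1/\ell m_0\leq\frac89+\frac23\omega(\ell)$ in both cases. Also $s/\ell m_0=\varrho/2m_0\leq\varrho/2.79$. As $K_{\alpha,4}(z)\geq s^4$, we conclude that
\[
 \B(z)-\tfrac23\omega(\ell)K_{\alpha,4}(z)\leq0.004+G(\varrho)e^{-1.2s^2}
 +\min\Bigl\{\frac89,\frac\varrho{2.79}\Bigr\}s^3 .
\]
For fixed $\varrho$ the right side is convex in $s^2\in[0,1]$, so it suffices to check the endpoints. At $s=0$ it is below $0.87$. At $s=1$ it is below $0.92$ on each of the ranges $[1.47,1.8]$, $[1.8,2.3]$ and $[2.3,\infty)$, by the three values of $G$ above.
\end{proof}

\subsection{The nonconstant modes}
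Let $P_\alpha=\Dop\mathbf 1_{\mathcal C_\alpha}$. Disjointness of the collars gives $\sum P_\alpha\leq1$, where the sum is over the curves of length at most $3/4$.

\begin{lemma}\label{lem:Q}
If $\ell_\alpha\leq3/4$, then $Q_\alpha\leq1.1\,\ell_\alpha^2\int_X|\mu|^2P_\alpha\,dA$.
\end{lemma}

\begin{proof}
The function $P_\alpha$ is the sum over preimages of the bounded solution $p\geq0$ of
\[
 p-\tfrac12\cos^2y\;p''=\mathbf 1_{\{|y|<\tau\}}
\]
on the cylinder. With $u=\pi/2-|y|$, the homogeneous equation has the solutions $1+y\tan y$ and $1-u\cot u$, whose Wronskian has absolute value $\pi/2$. Matching at $|y|=\tau$ shows that, outside the collar,
\[
 p=\frac{2m_0}{\pi\cos^2\tau}(1-u\cot u)\geq\frac{8m_0}{3\pi\ell^2}\,u^2\geq\frac{1.3}{\ell^2}\cos^2y .
\]
Here we used $m_0\geq1.535$. By orthogonality in $x$ and unfolding, the part of $Q_\alpha$ coming from $|y|\geq\tau$ is at most $(\ell^2/1.3)\int_X|\mu|^2P_\alpha\,dA$.

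It remains to bound the share of the collar, which we do one mode at a time. After a translation and possibly a reflection, mode $k\neq0$ has density proportional to $e^{-2|\xi_k|u}\sin^4u$ on $(0,\pi)$, and the collar lies in $\{u>\pi/2-\tau\}$. By \eqref{eq:tau}, $2|\xi_k|(\pi/2-\tau)\geq6$. Since $\sin u/u$ decreases, the share of the collar is at most
\[
 \frac1{24}\int_6^\infty u^4e^{-u}\,du=115e^{-6}<0.286 .
\]
Finally $1/(1.3\cdot0.714)<1.1$.
\end{proof}

\subsection{A directional Ricci bound}

\begin{proposition}\label{prop:dir}
For every unit vector $v$,
\[
 -\Ric(v,v)\leq3.975+2\pi\sum_\alpha\omega(\ell_\alpha)(a_\alpha^2+b_\alpha^2).
\]
\end{proposition}

\begin{proof}
The identity $(2-\Delta)\cos^2y=4\cos^4y$ gives $\Dop K_{\alpha,4}=\frac12K_{\alpha,2}$, as in \cite[Lemma 4.2]{Wu}. By unfolding and \eqref{eq:first},
\[
 \int_X|\mu|^2K_{\alpha,2}\,dA=Q_\alpha+\tfrac{3\pi}2(a_\alpha^2+b_\alpha^2).
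\]
Thus \eqref{eq:ricB} and Lemma~\ref{lem:berg} yield
\[
 -\Ric(v,v)\leq3.7+\tfrac43\sum_\alpha\omega(\ell_\alpha)Q_\alpha
 +2\pi\sum_\alpha\omega(\ell_\alpha)(a_\alpha^2+b_\alpha^2).
\]
Since $\ell^2\omega(\ell)\leq3/16$, Lemma~\ref{lem:Q} bounds the middle term by $\frac43\cdot1.1\cdot\frac3{16}=0.275$.
\end{proof}

\section{Twist deformations and the integrated Ricci bound}\label{sec:twist}

\subsection{Distortion of a twist}
The vector field $V_\alpha=r_\alpha^3J\lambda_\alpha$ generates the Fenchel--Nielsen twist, scaled so that time one is a Dehn twist \cite{W08}. For a multicurve $\sigma$ and $\theta\in\mathbb R^\sigma$, let $F_\theta$ be the time-one map of $\sum\theta_\alpha V_\alpha$. It preserves $\ell_\alpha$ and $V_\alpha$ for $\alpha\in\sigma$.

\begin{lemma}\label{lem:dist}
Let $u\leq3/2$. On the region where $\ell_\alpha\leq u$ for all $\alpha\in\sigma$,
\[
 F_\theta^*\gwp\leq\exp(e^{-11/u})\,\gwp\qquad(\theta\in\mathbb R^\sigma).
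\]
\end{lemma}

\begin{proof}
Since $J$ is parallel, \eqref{eq:second} gives the identity used in \cite[Lemma 5.1]{Wu}:
\[
 \tfrac12(\mathcal L_{V_\alpha}\gwp)(v,v)
 =3r_\alpha^2a_\alpha b_\alpha-r_\alpha^3\Hess r_\alpha(v,Jv)=-r_\alpha^3H_\alpha(v,Jv).
\]
Replacing $v$ by $e^{\varphi J}v$ leaves $U_\alpha$ unchanged and multiplies $Z_\alpha$ by $e^{-2i\varphi}$. Differentiating \eqref{eq:second} at $\varphi=0$, we get $|H_\alpha(v,Jv)|\leq|Z_\alpha|/2\pi r_\alpha$. By \eqref{eq:mass} and \eqref{eq:mk},
\[
 |(\mathcal L_{V_\alpha}\gwp)(v,v)|\leq\frac{\ell^2}{2\xi_1^2}\sum_{k\neq0}|c_k|^2
 \leq\frac{\ell^2}{4\pi\tanh^2(\ell/2)\sinh(4\pi\tau/\ell)}\int_{\mathcal C_\alpha}|\mu|^2dA .
\]
For $\ell\leq3/2$ we have $\ell/\tanh(\ell/2)<2.37$ and $4\pi\tau>11$, so the coefficient is below $e^{-11/\ell}$. Integer twists are isometries, so we may assume $|\theta_\alpha|\leq1/2$. Now sum over the disjoint collars and integrate along the flow.
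\end{proof}

\subsection{The energy comparison}
Let $\gamma$ be as in Theorem~\ref{thm:ricci}, and evaluate $a_\alpha,b_\alpha,H_\alpha$ on $\dot\gamma$. By compactness, only finitely many curves reach length $3/2$ along $\gamma$. Put
\[
 \mathcal E(x)=\sum_\alpha\int_{\{\ell_\alpha\leq x\}}b_\alpha^2\,dt .
\]

\begin{lemma}\label{lem:ang}
For $0<x<3/4$, we have $\mathcal E(x)\leq x^2L/100$.
\end{lemma}

\begin{proof}
We use the comparison path of \cite[Section 5]{Wu}. Sums below run over the curves whose length reaches $x$. By convexity, $I_\alpha=\{t:\ell_\alpha\leq2x\}$ is an interval inside $(0,L)$. Let $M_\alpha=\int_{I_\alpha}r_\alpha^{-6}dt$. Choose $|\kappa_\alpha|\leq1/2$ so that $\kappa_\alpha-5\int_{I_\alpha}b_\alpha r_\alpha^{-3}dt$ is an integer, and set $e_\alpha=\kappa_\alpha r_\alpha^{-3}/M_\alpha$. Define $\theta_\alpha$ on $I_\alpha$ to start at zero and satisfy
\[
 \theta_\alpha'=(e_\alpha-5b_\alpha)r_\alpha^{-3}.
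\]
Then $\theta_\alpha$ ends at an integer, and $\int_{I_\alpha}e_\alpha^2\,dt\leq1/4M_\alpha$.

The curves with $t\in I_\alpha$ are disjoint. Twisting $\gamma(t)$ about them by $\theta(t)$ gives a path whose projection to $\M_g$ is continuous and has the same endpoints as that of $\gamma$. By minimality its energy is at least $L$. Its velocity is the image under $dF_{\theta(t)}$ of $\dot\gamma+\sum(e_\alpha-5b_\alpha)J\lambda_\alpha$. By \eqref{eq:bessel}, this vector has squared norm at most
\[
 1+2\sum(e_\alpha-5b_\alpha)b_\alpha+\tfrac15\sum(e_\alpha-5b_\alpha)^2
 =1-5\sum b_\alpha^2+\tfrac15\sum e_\alpha^2 .
\]
With $\delta=e^{-11/2x}$, Lemma~\ref{lem:dist} therefore gives
\[
 e^{-\delta}L\leq L-5\,\mathcal E(x)+\tfrac1{20}\sum M_\alpha^{-1}.
\]
On $I_\alpha$ the function $r_\alpha$ falls from $\sqrt{2x}$ to $\sqrt x$ or below, and then returns. Since $r_\alpha'=a_\alpha$,
\[
 M_\alpha\int_{I_\alpha}a_\alpha^2\,dt\geq\Bigl(\int_{I_\alpha}|a_\alpha|r_\alpha^{-3}dt\Bigr)^2\geq\frac1{4x^2}.
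\]
So $\sum M_\alpha^{-1}\leq\frac45x^2L$ by \eqref{eq:bessel}, and $\mathcal E(x)\leq(x^2/125+\delta/5)L$. Finally $\delta\leq x^2/100$ for $x\leq3/4$.
\end{proof}

\subsection{Integration along the geodesic}

\begin{proof}[Proof of Theorem~\ref{thm:ricci}]
Let $\psi(\ell)=\bigl(\ell^{-1/2}-\sqrt{4/3}\,\bigr)_+^2$. The function $r\psi(r^2)$ has derivative $-\omega(r^2)$, and it vanishes for $r=r_\alpha$ at both ends of $\gamma$. Integrating by parts and using \eqref{eq:second},
\[
 \int_0^L\omega(\ell_\alpha)a_\alpha^2\,dt
 =\int_0^Lr_\alpha\psi(\ell_\alpha)r_\alpha''\,dt
 =\int_0^L\psi(\ell_\alpha)\bigl(3b_\alpha^2+r_\alpha H_\alpha\bigr)dt .
\]
Since $\ell^2\psi(\ell)\leq3/64$, \eqref{eq:HQ} and Lemma~\ref{lem:Q} give $\sum\psi(\ell_\alpha)r_\alpha H_\alpha<0.011$. By Fubini's theorem and Lemma~\ref{lem:ang},
\[
 \sum_\alpha\int_0^L(\omega+3\psi)(\ell_\alpha)\,b_\alpha^2\,dt
 =\int_0^{3/4}|\omega'+3\psi'|\,\mathcal E(x)\,dx\leq\Bigl(\frac34+\frac34\Bigr)\frac L{100}.
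\]
Hence $\sum\int\omega(\ell_\alpha)(a_\alpha^2+b_\alpha^2)\,dt\leq0.026L$. Proposition~\ref{prop:dir} completes the proof, because $3.975+2\pi\cdot0.026<4.14<25/6$.
\end{proof}

\section{Volumes of metric balls}\label{sec:ball}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
First suppose that $X$ is thick, and consider only the thick points of the ball. We argue as in \cite[Section 7]{Wu}. Put $m=6g-7$, $A=25/6$ and $\kappa=\sqrt{A/m}$. Along a geodesic from a lift of $X$, write the polar volume density as $y^m$, and let $q=-\Ric(\dot\gamma,\dot\gamma)$. The Riccati inequality gives $y''\leq qy/m$, and nonpositive curvature gives $y'\geq0$. Hence
\[
 \bigl(\log(y'^2+\kappa^2y^2)\bigr)'\leq\kappa+\frac q{m\kappa},\qquad y(0)=0,\quad y'(0)=1 .
\]
If the geodesic minimizes in $\M_g$ up to time $t$ and is thick at that time, then Theorem~\ref{thm:ricci} yields
\[
 y(t)^m\leq(m/A)^{m/2}e^{\sqrt{Am}\,t}\leq m^{m/2}e^{5\sqrt g\,t}.
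\]
Every thick point of the ball is reached in this way, and $|S^m|\,m^{m/2}\leq e^{Cg}$. By the area formula, the thick part of $B(X,R)$ has volume at most $\exp(Cg+5\sqrt gR)$.

For arbitrary $X$, the map $\Psi$ of Lemma~\ref{lem:flow} sends $B(X,R)$ into the thick part of $B(\Psi X,R+C\sqrt g)$. It loses at most a factor $e^{Cg}$ in volume, and the theorem follows.
\end{proof}

Taking $R>D_g$ and using $\log\Vol\M_g=2g\log g+O(g)$ and \eqref{eq:forget}, we obtain the lower bound in Theorem~\ref{thm:const}:
\begin{equation}\label{eq:lower}
 D_{g,n}\geq D_g\geq\tfrac25\sqrt g\log g-C\sqrt g .
\end{equation}

\section{Separating the punctures from the genus}\label{sec:punct}

Remove from a thick surface the cusp neighborhoods bounded by horocycles of length $1$. What remains has uniformly bounded geometry and area at most $2\pi N$. It therefore has a triangulation with at most $CN$ triangles which is $C$-bi-Lipschitz to an equilateral one; compare \cite[Section 4.5]{Bu}. Below, spheres with only two special points are understood to be contracted.

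\begin{lemma}\label{lem:sep}
Let $P$ be a set of punctures of $X$. Then $X$ is within $C\sqrt N$ of a surface with one node, cutting off a sphere which carries exactly the punctures in $P$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flow} we may assume $X$ is thick. Take a spanning tree of the dual graph of the triangulation, and join it to each cusp of $P$ by an arc in one triangle. A thin neighborhood of the tree, these arcs and these cusps is a disc with puncture set $P$. Its boundary has length at most $CN$, and we pinch it.
\end{proof}

\begin{lemma}\label{lem:pointed}
The space of spheres with one distinguished puncture and $n$ unlabelled punctures has diameter at most $C\sqrt n$.
\end{lemma}

\begin{proof}
Fix a trivalent tree with $n+1$ leaves and diameter $O(\log n)$. By \eqref{eq:CP}, every point is within $C\sqrt n$ of the maximally noded sphere with this dual tree, with the distinguished puncture at some leaf. Two leaves can be exchanged by $O(\log n)$ elementary moves. Each move takes place in a four-punctured sphere and has bounded length.
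\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
\emph{Upper bounds.} Apply Lemma~\ref{lem:sep} to two given surfaces, with $P$ the set of all punctures, and then move the two components separately. For $g\geq1$, Lemma~\ref{lem:pointed} and \eqref{eq:forget} give
\begin{equation}\label{eq:reduce}
 D_{g,n}\leq D_{g,1}+C\sqrt{g+n},\qquad
 D^*_{g,n}\leq D_{g,1}+D^*_{0,n+1}+C\sqrt{g+n}.
\end{equation}
Cutting off a prescribed half of the punctures of a labelled sphere gives
\[
 D^*_{0,2^{j+1}+2}\leq\sqrt2\,D^*_{0,2^j+2}+C\,2^{j/2}.
\]
So $D^*_{0,n}\leq C\sqrt n\log n$. With \eqref{eq:CP}, both upper bounds follow.

\emph{Unlabelled lower bound.} By \eqref{eq:bessel}, the function $\bigl(\sum_\alpha(1-r_\alpha)_+^2\bigr)^{1/2}$ is $5^{-1/2}$-Lipschitz. It vanishes at thick surfaces and tends to $\sqrt{3g-3+n}$ at maximally noded ones. Hence
\[
 D^*_{g,n}\geq D_{g,n}\geq\sqrt{5(3g-3+n)} .
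\]
Combined with \eqref{eq:lower}, this proves the lower bound for $D_{g,n}$.

\emph{Labelled lower bound.} We may assume that $g+n$ is large. Put $m=\lfloor n/2\rfloor$ and $h=g+m$. Gluing the punctures in pairs is a $1$-Lipschitz map $\overline{\M}{}^*_{g,2m}\to\overline\M_h$. Its image contains every maximally noded surface, since $m$ edges can be removed from the dual graph without disconnecting it. So all surfaces of genus $h$ having a pants decomposition with lengths at most $1$ lie in a single ball of radius $D^*_{g,n}+C\sqrt h$.

There are at least $h^he^{-Ch}$ connected cubic graphs on $2h-2$ vertices \cite{Bo}, each with at most $e^{Ch}$ automorphisms. By Wolpert's Fenchel--Nielsen formula for the volume form, each of them accounts for a set of such surfaces of volume at least $e^{-Ch}$. These sets are disjoint by the collar lemma. Theorem~\ref{thm:ball} now gives $D^*_{g,n}\geq\frac15\sqrt h\log h-C\sqrt h$.
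\end{proof}

We record a consequence for Section~\ref{sec:final}. Fix a once-punctured torus. A \emph{bouquet} of genus $g$ is a possibly noded sphere with one free puncture and $g$ copies of this torus attached. For $q\geq1$, let $O_{g,q}\in\overline\M{}^*_{g,q}$ consist of a fixed bouquet attached to a fixed sphere $S_q$ carrying the $q$ labelled punctures.

\begin{lemma}\label{lem:clean}
Suppose $Y\in\overline\M{}^*_{g,q}$ consists of a smooth component of genus $g_0$ carrying all $q$ punctures, with once-punctured components of genus at most $K$ attached to it. Then
\[
 d(Y,O_{g,q})\leq C\sqrt{g_0+q}\,\log(g_0+q+1)+C_K\sqrt g .
\]
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:sep} to gather all the nodes on a sphere. By Theorem~\ref{thm:order}, the remaining component, of type $(g_0,q+1)$, can be moved within the stated cost to $S_q$ joined to a sphere carrying the last node and $g_0$ tori. Move all the small components to bouquets at the same time, at cost $C_K\sqrt g$. We now have $S_q$ attached to a bouquet of genus $g$, and Lemma~\ref{lem:pointed} finishes the proof.
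\end{proof}

\section{Selecting small and common pieces}\label{sec:pieces}

\subsection{A lemma on ribbon graphs}
The genus of a ribbon graph is the total genus of its thickening, that is, half the rank of its intersection form. Deleting an edge, or splitting a vertex in two along its cyclic order, lowers the genus by $0$ or $1$. Deleting an edge which borders two different faces preserves both the genus and the number of components.

We need the following bound for Davenport--Schinzel sequences \cite{DS,Sh}. If a word on $d$ letters has no two equal consecutive letters and no alternating subsequence $uwuw\ldots$ of length $m$, then its length is at most $C_{m,\eps}d^{1+\eps}$ for every $\eps>0$.

\begin{lemma}\label{lem:DS}
Let $B$ be a ribbon graph with $V$ vertices and $P$ pairs of distinct adjacent vertices. If every set of at most three vertices spans a subgraph of genus less than $K$, then $\gen B\leq C_{K,\eps}(V+P)V^\eps$.
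\end{lemma}

\begin{proof}
Let $B^\circ$ be $B$ without its loops. Rationally, $H_1(B)=\Lambda\oplus H_1(B^\circ)$, where $\Lambda$ is spanned by the loops. The intersection form has rank at most $2KV$ on $\Lambda$. For an adjacent pair $v,w$, let $B_{vw}$ be the graph of edges joining $v$ to $w$. Its cycles meet only the loops at $v$ and $w$, so they pair with $\Lambda$ in rank at most $2K$. The spaces $H_1(B_{vw})$ span a subspace of $H_1(B^\circ)$ of codimension at most $P$. Thus
\[
 \gen B\leq\gen B^\circ+KV+(2K+1)P .
\]

At each vertex $v$ of $B^\circ$, list the edges in order and record their other endpoints. Suppose that $e_0,f_0,\dots,e_{2K},f_{2K}$ occur in this order, with all $e_i$ leading to $u$ and all $f_i$ leading to $w\neq u$. The cycles $e_i-e_{i-1}$ and $f_j-f_{j-1}$ meet only at $v$. Their $2K\times2K$ intersection matrix is bidiagonal with diagonal entries $\pm1$. Then $u,v,w$ span genus at least $K$, contrary to the hypothesis.

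Hence the words at all the vertices together contain at most $C_{K,\eps}PV^\eps$ maximal runs of equal letters. Split each vertex into its runs. The genus drops by at most the number of runs. What remains is a disjoint union of splittings of the graphs $B_{vw}$, and has genus at most $KP$.
\end{proof}

\subsection{Chords, blocks and steps}
Fix $0<\eps<1/30$, put $K=\lceil1/\eps\rceil$, and let $g$ be large in terms of $\eps$. Triangulate a thick surface $X\in\M_{g,1}$ as in Section~\ref{sec:punct}. From the dual graph, delete edges bordering two different faces until one face remains. This leaves a connected ribbon graph $G$ of genus $g$, with at most $Cg$ vertices, all of degree at most three.

Thicken $G$ to a flat surface $R$, using one unit square for each vertex and one for each edge, so that $G$ runs through the centers of the squares. Only finitely many local configurations occur, so $R$ has a $C$-bi-Lipschitz embedding in $X$.

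Let $H\subset G$ be a connected spanning subgraph with one face, and call $h=g-\gen H$ the \emph{remaining genus}. Initially $H$ is a spanning tree. For $1/4\leq t\leq3/8$, let $H^t\subset R$ be the $t$-neighborhood of $H$ in the sup norm. Its boundary is a circle of length at most $C_0g$. Each of the $2h$ edges outside $H$ contains a \emph{chord}, a segment of length $2-2t$ with its ends on this circle. The circles for different $t$ correspond side by side, by $2$-bi-Lipschitz maps which match the ends of chords. We measure lengths at $t=1/4$, where these ends are at least $1/2$ apart.

Given $g^{1/4}\leq s\leq g^{3/4}$, divide the circle into $V=\lceil C_0g/s\rceil$ consecutive half-open arcs of length $s$, allowing the last ones to be short or empty. We call these arcs \emph{blocks}. The \emph{block graph} has the blocks as vertices and the chords as edges, ordered along each block. Its degrees are at most $3s$. It arises from a one-vertex, one-face graph with $2h$ edges by $V-1$ splittings, so its genus is at least $h-V$.

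A \emph{step} is a subgraph of the block graph, with $v$ vertices and genus $p\geq Kv$, whose components each have one face and positive genus. These components are the \emph{pieces} of the step. Any subgraph with $p\geq Kv>0$ can be pruned to a step of the same genus.

\begin{lemma}\label{lem:advance}
Given a step, there is a one-face graph $H'\subset G$ containing $H$ and the chords of the step, whose remaining genus $h'$ satisfies $h-p-v\leq h'\leq h-p$.
\end{lemma}

\begin{proof}
The step has $e\leq2p+v$ edges. Adding them to $H$ raises the genus by some $p'\geq p$ and produces $f=e-2p'+1$ faces. As long as there are several faces, some unused edge joins two different ones, because $G$ has only one. Adding such an edge merges two faces and raises the genus by one. The total gain is $p'+f-1=e-p'$, which lies between $p$ and $p+v$.
\end{proof}

\begin{lemma}\label{lem:dich}
If $h\geq\eps g$, then at least one of the following holds.
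\begin{enumerate}
\item[(a)] There is a step of genus at least $c_\eps g/s$ whose pieces have genus at most $3K$.
\item[(b)] At least $g^{1-\eps}$ pairs of distinct blocks are joined by chords.
\end{enumerate}
For $s=g^{1/2+\eps}$, alternative \textup{(a)} holds.
\end{lemma}

\begin{proof}
Take a maximal disjoint family of sets of at most three blocks, each spanning genus at least $3K$. If the family has at least $h/40s$ members, keep a subgraph of genus exactly $3K$ on each of them. This gives (a).

Otherwise delete the blocks of the family. Fewer than $h/4$ edges disappear, so the genus is still at least $h-V-h/4\geq h/2$. By maximality, Lemma~\ref{lem:DS} applies with $3K$ and $\eps/2$. It gives $h/2\leq C_\eps(V+P)V^{\eps/2}$, and (b) follows because $V\leq Cg^{3/4}$. If $s=g^{1/2+\eps}$, then $V^2<g^{1-\eps}$, so (b) is impossible.
\end{proof}

\subsection{Common steps}
We \emph{realize} a piece in $R$ as the union of its chords and, in each of its blocks, the shortest subarc containing their ends. This is a metric ribbon graph with one face. Put
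\[
 \sigma=g^{1/3-\eps},\qquad b=\lceil g^{6\eps}\rceil,\qquad s_1=b\sigma .
\]

\begin{lemma}\label{lem:common}
Suppose that \textup{(b)} holds with $s=s_1$ for two surfaces $X$ and $Y$, with their respective graphs $H$. Then they have isomorphic steps of genus at least $cg^{2/3-4\eps}$, and corresponding pieces have $C$-bi-Lipschitz realizations.
\end{lemma}

\begin{proof}
On each surface keep one chord for each joined pair of distinct blocks, and divide each block into $b$ cells of length $\sigma$. Choose a uniformly random bijection $\pi$ from the blocks of $X$ to those of $Y$. Independently, choose a uniform integer shift $u_i\in(-b,b)$ for each block $i$. Let cell $a$ of block $i$ correspond to cell $a+u_i$ of block $\pi(i)$, when the latter exists. Chords $e$ of $X$ and $f$ of $Y$ \emph{match} if their ends lie in corresponding cells. Each chord matches at most one other. Since $Vb\asymp g/\sigma$, the expected number of matches is at least
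\[
 \frac{g^{2-2\eps}}{(2Vb)^2}\geq cg^{2/3-4\eps}.
\]

Two matches $(e,f)$ and $(e',f')$ \emph{conflict} if $e$ and $e'$ have ends in equal or adjacent cells of one block. Condition on a match $(e,f)$, including the pairing of its ends. This fixes $\pi$ and $u$ on two blocks. There are $O(\sigma^2)$ candidates for a conflicting pair $(e',f')$. For each of them the other end of $e'$ lies in a third block, so the pair matches with probability at most $1/((V-2)(2b-1))\leq C\sigma/g$. The conditional probability of a conflict is therefore at most $C\sigma^3/g\leq1/2$.

Some outcome thus has $E\geq cg^{2/3-4\eps}$ matches without conflicts. Within corresponding blocks their ends occur in the same order, so they form isomorphic ribbon graphs. Two ends in one block are at least two cells apart, so corresponding distances agree up to a bounded factor.

The common graph is simple. Its faces have length at least three, except in components with at most one edge. By Euler's formula its genus is at least $E/6-V/2$. Since $V\leq Cg^{2/3-5\eps}$, this is at least $\max\{E/7,KV\}$. Prune the two copies in the same way to obtain the steps.
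\end{proof}

\section{Proof of the explicit upper bounds}\label{sec:final}

\subsection{Stretching annuli}
The next estimate is of the same kind as the bounds for grafting rays in \cite{Ab}. What matters here is the coefficient of $\log k$.

\begin{lemma}\label{lem:stretch}
Suppose $X$ contains disjoint annuli whose cores form a multicurve and whose moduli satisfy $\sum1/M_i\leq k^2N$, where $k\geq1$. Let $X^\infty$ be the noded surface obtained by cutting along the cores and attaching half-infinite cylinders. Then, in moduli space,
\[
 d(X,X^\infty)\leq\sqrt{2\pi N}\log k+\sqrt{8\pi N}.
\]
\end{lemma}

\begin{proof}
Lengthen the annuli to moduli $e^{2t}M_i$. This path converges to $X^\infty$, and its speed is at most $\sqrt{2\pi N}$ by \eqref{eq:linch}. The same path is obtained by stretching only the middle halves of the annuli. So its velocity is also represented by a Beltrami differential of absolute value $2$ supported on those halves.

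In an annulus of modulus $M$ with its own hyperbolic metric, the middle half has area $2\pi/M$. By the Schwarz lemma its area in the surface is no larger. The speed is therefore also at most $\sqrt{8\pi N}\,ke^{-t}$. Use the first bound for $t\leq\log k$ and the second afterwards.
\end{proof}

For a metric ribbon graph $\Gamma$ with one face, let $S(\Gamma)$ be the once-punctured surface obtained by attaching a half-infinite flat cylinder along the face. A $C$-bi-Lipschitz isomorphism of such graphs extends, as a product on the cylinder, to a uniformly quasiconformal map of the surfaces.

\begin{proposition}\label{prop:pinch}
Perform $k$ successive steps on a thick $X\in\M_{g,1}$, enlarging $H$ by Lemma~\ref{lem:advance} after each, and suppose that they produce at least two pieces. Then $X$ is within $\sqrt{4\pi g}\log k+C\sqrt g$ of a noded surface consisting of one central component, which carries the puncture, and the surfaces $S(\Gamma)$ of the realized pieces attached to it. If the final remaining genus is $h$, then the central component has genus at most $h+\eps g$.
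\end{proposition}

\begin{proof}
Let $H_0\subset\dots\subset H_k$ be the successive graphs, and put $t_j=\frac14+\frac j{8k}$. For $0\leq j<k$, realize the pieces of step $j$ using the circle $\partial H_j^{t_j}$. They lie in $H_{j+1}^{t_j}\setminus\operatorname{int}H_j^{t_j}$, and these sets are disjoint for different $j$. So all the pieces are disjoint subgraphs of the square grid of mesh $1/8k$ in $R$. Their total length is at most $Ckg$.

Their $1/24k$-neighborhoods are disjoint. Each is $C$-bi-Lipschitz to the graph with a flat cylinder of height $1/24k$ attached along its face, since only finitely many local configurations occur in a grid. Give each neighborhood the conformal structure of this model. This moves $X$ a bounded Teichm\"uller distance, hence a distance at most $C\sqrt g$ by \eqref{eq:linch}. The cylinders now satisfy $\sum1/M_i\leq Ck^2g$, and Lemma~\ref{lem:stretch} gives the distance bound.

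Each piece has a single boundary curve, so the complement of the pieces is connected. Its genus is $g-\sum p$, summed over the steps. By Lemma~\ref{lem:advance} this is at most $h+\sum v$, and $\sum v\leq\sum p/K\leq\eps g$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
The lower bound is \eqref{eq:lower}. By \eqref{eq:reduce} and Lemma~\ref{lem:flow}, for the upper bound it suffices to estimate the distance between two thick surfaces $X,Y\in\M_{g,1}$.

While both remaining genera are at least $\eps g$, use blocks of length $s_1$. If alternative (a) of Lemma~\ref{lem:dich} holds on one of the surfaces, perform that step on that surface. Otherwise (b) holds on both, and we perform the common step of Lemma~\ref{lem:common} on both. Each step lowers the remaining genus by at least $c_\eps g^{2/3-5\eps}$. So this phase uses at most $C_\eps g^{1/3+5\eps}$ steps.

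At its end one surface, say $X$, has remaining genus below $\eps g$. Continue on $Y$ alone, with $s=g^{1/2+\eps}$ and steps of type (a), until the same holds for $Y$. The numbers of steps satisfy
\[
 k_X\leq C_\eps g^{1/3+5\eps},\qquad k_Y\leq C_\eps g^{1/2+\eps}.
\]
Every piece has genus $o(g)$: in a common step each cell contains at most one chosen end. So there are many pieces, and Proposition~\ref{prop:pinch} applies. It takes $X$ and $Y$ to noded surfaces $X^\infty$ and $Y^\infty$ at total cost at most
\[
 \sqrt{4\pi g}\,\bigl(\tfrac56+6\eps\bigr)\log g+C_\eps\sqrt g .
\]

Let $q$ be the number of common pieces, so that $q\leq\sum v\leq\eps g$. Corresponding common components of $X^\infty$ and $Y^\infty$ are at bounded Teichm\"uller distance. By \eqref{eq:linch} and the product structure of the strata, they can all be made equal at cost $C\sqrt g$.

Now detach the common components, labelling the nodes where they were attached. This leaves two points of one space $\overline\M{}^*_{g',q+1}$. Each has a central component of genus at most $2\eps g$, and its other components have genus at most $3K$. By Lemma~\ref{lem:clean}, both points are within $C\sqrt{\eps g}\log g+C_\eps\sqrt g$ of $O_{g',q+1}$. Reattaching the fixed common components does not increase distances. Therefore
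\[
 \limsup_{g\to\infty}\frac{D_{g,1}}{\sqrt g\log g}\leq\tfrac53\sqrt\pi+C\sqrt\eps ,
\]
and we let $\eps\to0$.

For the last assertion, use only steps of type (a) with $s=g^{1/2+\eps}$. Proposition~\ref{prop:pinch} and Lemma~\ref{lem:clean} then put every point of $\M_{g,1}$ within
\[
 \bigl(\sqrt\pi+C\sqrt\eps\bigr)\sqrt g\log g+C_\eps\sqrt g
\]
of $O_{g,1}$. Fill in the puncture, and take a point of $\M_g$ close to the image of $O_{g,1}$.
\end{proof}

\end{document}
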